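\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\renewcommand{\labelitemi}{$\circ$}

\title[The Bartnik mass of round balls]{Smoothing of corners and the Bartnik mass of round balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quasi-local mass that R.~Bartnik introduced in 1989 has been expected to agree with the Schwarzschild mass on rotationally symmetric domains. We show that this is false in every dimension $n\geq3$. For example, if $\rho<\pi/2$ is close to $\pi/2$, the geodesic ball $B_\rho$ of the unit sphere $S^n$ has a smooth asymptotically flat extension with non-negative scalar curvature, with no closed minimal hypersurface, and with mass
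$$
m<\frac12\,\sin^n\rho .
$$
The right side is the mass of the Schwarzschild extension of $B_\rho$. For $n=3$, it follows that the Bartnik mass of a round convex ball can be smaller than its Hawking mass and than the outer mass of H.~L.~Bray. One step of the proof resembles the gluing step in the doubling procedure of M.~Eichmair and T.~Koerber: we smooth a corner so that a family of mean-convex hypersurfaces crossing it stays mean-convex.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact, connected Riemannian manifold of dimension $n\geq 3$ with non-empty boundary and non-negative scalar curvature. Mean curvatures are computed as the divergence of the outward normal, so that the Euclidean unit sphere has mean curvature $n-1$. We write $\bar\gamma$ for the metric of this sphere and $\omega_{n-1}$ for its area.

We call a Riemannian manifold \emph{horizon-free} if it contains no closed immersed minimal hypersurface. We say that $(M,g)$ is an \emph{admissible extension} of $\Omega$ if it has the following three properties.
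\begin{itemize}
\item $(M,g)$ is a smooth, complete, asymptotically flat manifold without boundary whose scalar curvature $R(g)$ is non-negative.
\item $\Omega$ embeds isometrically into $(M,g)$.
\item $(M,g)$ is horizon-free.
\end{itemize}
Let $m(g)$ denote the ADM mass. R.~Bartnik \cite{B89} has defined the quasi-local mass
\begin{equation}\label{bartnik}
m_B(\Omega)=\inf\{m(g):(M,g)\text{ is an admissible extension of }\Omega\}.
\end{equation}

\begin{rema}\label{variants}
Many variants of \eqref{bartnik} are in use; see \cite{J,Mc24}. One may allow a corner along $\partial\Omega$. One may also forbid only those minimal hypersurfaces that are stable spheres, that lie outside of $\Omega$, or that enclose $\Omega$. Each of these changes enlarges the class of extensions. The upper bounds in this paper therefore hold for all of these variants.
\end{rema}

Suppose that $\Omega$ is rotationally symmetric and that $\partial\Omega$ is a round sphere of radius $r$ and mean curvature $H>0$. The same boundary data are induced on a coordinate sphere in the Schwarzschild manifold of mass
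\begin{equation}\label{spherical}
m_S(\Omega)=\frac{r^{n-2}}{2}\,\bigg(1-\frac{r^2\,H^2}{(n-1)^2}\bigg).
\end{equation}
This number is called the spherical mass. Agreement with it is one of the properties that R.~Bartnik asks of a quasi-local mass; see \cite{B02}. The identity
\begin{equation}\label{question}
m_B(\Omega)=m_S(\Omega)
\end{equation}
is also the simplest case of his conjectures \cite{B89,B02} that the boundary data of $\Omega$ have a unique static vacuum extension and that this extension has mass $m_B(\Omega)$.

For $n=3$, the identity \eqref{question} is often regarded as a consequence of the following theorem of G.~Huisken and T.~Ilmanen. Recall that a closed surface is outer-minimizing if no surface that encloses it has less area.

\begin{thm}[\cite{HI}]\label{HI thm}
Let $(M,g)$ be an asymptotically flat manifold of dimension $3$ with $R(g)\geq0$. Let $\Sigma\subset M$ be a connected, outer-minimizing surface that bounds a compact domain. Then
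$$
m(g)\geq m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\,\pi}}\,\bigg(1-\frac{1}{16\,\pi}\int_\Sigma H^2\bigg).
$$
\end{thm}

In rotational symmetry, the Hawking mass $m_H(\partial\Omega)$ equals $m_S(\Omega)$. However, $\partial\Omega$ need not be outer-minimizing in an admissible extension. What Theorem \ref{HI thm} bounds is the outer mass $m_{\rm out}(\Omega)$ of H.~L.~Bray \cite{Bray}, for which the absence of horizons is replaced by the requirement that $\partial\Omega$ be outer-minimizing.

The relation between the different definitions has been studied by J.~L.~Jauregui \cite{J} and by S.~McCormick \cite{Mc20}. They show in several cases that the choice of boundary condition is immaterial, and \cite{J} contains an inequality between a no-horizon mass and the outer mass. These results do not decide \eqref{question}. Upper bounds for the Bartnik mass have been obtained by C.~Mantoulidis and R.~Schoen \cite{MS} for minimal boundaries and later for boundaries of constant mean curvature; see, e.g., \cite{CCMM,MWX,CH}. The collar method of \cite{MS} produces a mean-convex foliation that starts at the boundary. Such a boundary is outer-minimizing, so this method alone cannot go below the Hawking mass. M.~T.~Anderson and J.~L.~Jauregui \cite{AJ} have found flat, far from symmetric balls for which the infimum in the Bartnik mass is not attained. To our knowledge, \eqref{question} has been neither proved nor disproved.

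\subsection*{Outline of the results}
We show that \eqref{question} fails when $\partial\Omega$ is close to being minimal. We scale so that $r=1$.

\begin{thm}\label{main}
Let $n\geq3$ and $\theta\in(0,1]$. There are $c>0$ and $\varepsilon_0>0$ for which the following is true. Let $\Omega$ be a closed centered ball in the interior of a rotationally symmetric $n$-manifold with non-negative scalar curvature. Assume that
\begin{itemize}
\item $\partial\Omega$ is a round sphere of radius $1$ with mean curvature $\varepsilon\in(0,\varepsilon_0)$, and
\item every centered sphere in $\Omega$ has mean curvature at least $\theta\,\varepsilon$.
\end{itemize}
Then $\Omega$ has an admissible extension $(M,g)$ that is diffeomorphic to $\mathbb R^n$, is isometric to a Schwarzschild end outside of a compact set, and satisfies
$$
m(g)\leq\frac12-c\,\varepsilon^2\,|\log\varepsilon|<\frac12-\frac{\varepsilon^2}{2\,(n-1)^2}=m_S(\Omega).
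$$
\end{thm}

Theorem \ref{main} applies to stars of constant density, and also to stars surrounded by vacuum.

\begin{coro}\label{examples}
Let $n\geq 3$.
\begin{itemize}
\item If $\rho<\pi/2$ is sufficiently close to $\pi/2$, the geodesic ball $B_\rho$ of the unit sphere $S^n$ satisfies $m_B(B_\rho)<\frac12\,\sin^n\rho=m_S(B_\rho)$.
\item There are a smooth, rotationally symmetric, horizon-free metric $g$ on $\mathbb R^n$ with $R(g)\geq0$ and a centered ball $\Omega$ such that $g$ is Schwarzschild outside of a compact subset of the interior of $\Omega$ and $m_B(\Omega)<m(g)$.
\end{itemize}
\end{coro}

\begin{coro}\label{consequences}
Let $n=3$ and let $\Omega$ be as in Theorem \ref{main}. Then
$$
m_B(\Omega)<m_H(\partial\Omega)\leq m_{\rm out}(\Omega).
$$
Moreover, either the boundary data of $\Omega$ have more than one static vacuum extension, or no static vacuum extension of these data has mass $m_B(\Omega)$.
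\end{coro}

\begin{rema}
We do not decide which alternative in Corollary \ref{consequences} occurs. We also do not determine the value of $m_B(\Omega)$.
\end{rema}

At the level of boundary data, no symmetry is needed. Let $\mathcal P$ be the set of smooth metrics on $S^{n-1}$ that can be joined to a round metric by a smooth path of metrics with positive scalar curvature. This set is open in the $C^2$-topology. If $n=3$, it contains every metric with positive Gauss curvature, by uniformization.

\begin{thm}\label{data}
Let $n\geq3$, $\gamma\in\mathcal P$, and $\theta\in(0,1]$. There are $c>0$ and $\varepsilon_0>0$ for which the following is true. Let $\varepsilon\in(0,\varepsilon_0)$ and let $H\in C^\infty(S^{n-1})$ satisfy $\theta\,\varepsilon\leq H\leq\varepsilon$. Then there is a horizon-free, asymptotically flat metric $g$ on $S^{n-1}\times[0,\infty)$ with $R(g)\geq0$ such that the boundary has induced metric $\gamma$ and mean curvature $H$ with respect to the normal pointing to infinity, and
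$$
m(g)\leq\frac12\,\bigg(\frac{|S^{n-1}|_\gamma}{\omega_{n-1}}\bigg)^{\frac{n-2}{n-1}}-c\,\varepsilon^2\,|\log\varepsilon| .
$$
\end{thm}

If $n=3$ and $\varepsilon$ is small, this bound is less than the Hawking mass of the boundary.

\subsection*{Outline of the proof}
The following picture motivates the construction but is not used in the proof. Double a three-dimensional Schwarzschild exterior of mass $1/2$ across its horizon. To leading order, the graph of a small function $z$ over the horizon has mean curvature $-\Delta z+z$ and area $4\,\pi+\frac12\int(|\nabla z|^2+z^2)$. The one-sided bound $-\Delta z+z\leq\varepsilon$ allows $z$ to be positive on most of the sphere and to have a narrow logarithmic dip into the second sheet, with $\int|\nabla z|^2\gg\varepsilon^2$. The exterior of such a graph contains only a part of the horizon. Its mass is smaller than the spherical mass of a round sphere with the same area and mean curvature $\varepsilon$. If we attach an exterior of this kind to $\Omega$, we obtain a corner at which the mean curvature drops. We have to smooth this corner and show that no minimal hypersurface runs across it.

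A similar step appears in the work of M.~Eichmair and T.~Koerber \cite[\S3]{EK}. They double an asymptotically flat half-space and smooth the resulting corner by the method of P.~Miao \cite{Miao}, according to which a drop in mean curvature is a distributional source of non-negative scalar curvature. They control the horizon by observing that a strictly mean-convex hypersurface that crosses the corner orthogonally survives a smoothing in the normal direction, and so remains a barrier. Our barriers cross the corner almost tangentially, and we use a whole family of them to exclude horizons altogether. Since $\Omega$ must not change, we smooth on one side only and avoid the conformal correction in \cite{Miao,EK}; see Proposition \ref{smoothing}. Other one-sided deformations of this type are given in \cite{BMN,J,BH}.

In detail, we choose a small positive function $u$ on $\partial\Omega$ with $\Delta u\leq\theta\,\varepsilon/3$ whose Dirichlet energy is at least of order $\varepsilon^2\,|\log\varepsilon|$; see Lemma \ref{function}. Let $s$ be the signed distance from $\partial\Omega$. Just outside of $\Omega$, we let the mean curvature of the level sets of $s$ drop to $\theta\,\varepsilon/3+\Delta u$. The level sets of $s-u$ are then strictly mean-convex on both sides of the corner and within the smoothing layer; see Lemma \ref{barriers}. The area of $T=\{s=u\}$ is less than that of $\partial\Omega$ by about half of the Dirichlet energy of $u$; see Lemma \ref{area}. Finally, we continue the metric beyond $T$ with a collar as in \cite{MS}, so that the mass is controlled by the area of $T$; see Proposition \ref{extension}.

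\section{Smoothing of a corner}

Throughout this section, $\Sigma$ is a closed manifold of dimension $n-1$ and
$$
g^0=ds^2+\gamma^0_s
$$
is a smooth metric on $\Sigma\times[0,a]$ with $R(g^0)\geq0$. We write $H^0_s$ for the mean curvature of $\Sigma\times\{s\}$ with respect to $\partial_s$. We lower this mean curvature to a prescribed function within an arbitrarily thin layer.

\begin{prop}\label{smoothing}
Let $k\in C^\infty(\Sigma)$ satisfy
\begin{equation}\label{k condition}
k<H^0_0\qquad\text{and}\qquad \frac{n}{n-1}\,k^2<R(\gamma^0_0).
\end{equation}
For every sufficiently small $\delta>0$, there is a smooth metric $g=ds^2+\gamma_s$ on $\Sigma\times[0,\infty)$, whose slices have mean curvature $H_s$, such that
\begin{itemize}
\item $g=g^0$ near $\Sigma\times\{0\}$,
\item $R(g)\geq0$ and $k\leq H_s\leq H^0_s$ for $0\leq s\leq\delta$,
\item $\gamma_s=e^{\frac{2\,(s-\delta)\,k}{n-1}}\,\gamma_\delta$ for $s\geq\delta$, and
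\item $\sup_{0\leq s\leq\delta}|\gamma_s-\gamma^0_0|_{C^2(\Sigma)}\to0$ as $\delta\searrow0$.
\end{itemize}
If every $\gamma^0_s$ is conformal to $\gamma^0_0$, then so is every $\gamma_s$.
\end{prop}

\begin{proof}
Write $\gamma^0_s=e^{\frac{2\,f^0_s}{n-1}}\,\sigma_s$, where $\sigma_s$ has the same area element as $\gamma^0_0$. Then $f^0_0=0$ and $H^0_s=\partial_sf^0_s$. Let $q_s=\frac14\,|\partial_s\sigma_s|^2_{\sigma_s}$.

Let $\delta\in(0,a)$ be so small that $k<H^0_s$ for $0\leq s\leq\delta$. Choose a smooth non-decreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ near $0$ and $\chi=1$ on $[\delta/2,\infty)$. Set
$$
\tau(s)=\int_0^s(1-\chi(t))\,\mathrm dt,\qquad
f_s=\int_0^s\big[(1-\chi(t))\,H^0_t+\chi(t)\,k\big]\,\mathrm dt,\qquad
\gamma_s=e^{\frac{2\,f_s}{n-1}}\,\sigma_{\tau(s)} .
$$
Then $H_s=(1-\chi)\,H^0_s+\chi\,k$. Every claim except for $R(g)\geq0$ can be read off from these formulas.

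Let $0\leq s\leq\delta$. Below, $C$ depends on $g^0$ and $k$, but not on $\delta$ or $\chi$. Since $\chi$ is non-decreasing,
$$
0\leq s-\tau(s)\leq\delta\,\chi(s)\qquad\text{and}\qquad |f_s-f^0_s|_{C^2(\Sigma)}\leq C\,\delta\,\chi(s).
$$
It follows that
$$
R(\gamma_s)\geq R(\gamma^0_s)-C\,\delta\,\chi
$$
and
$$
\frac14\,\big|\partial_s(\sigma_{\tau(s)})\big|^2_{\sigma_{\tau(s)}}=(1-\chi)^2\,q_{\tau(s)}\leq(1-\chi)\,q_s+C\,\delta\,\chi .
$$
The only term that is unbounded as $\delta\searrow0$ has a favorable sign:
$$
\partial_sH_s=(1-\chi)\,\partial_sH^0_s-\chi'\,(H^0_s-k)\leq(1-\chi)\,\partial_sH^0_s .
$$
By convexity, $H_s^2\leq(1-\chi)\,(H^0_s)^2+\chi\,k^2$. We apply Lemma \ref{scalar formula} to $g$ and to $g^0$ and insert these four estimates. This gives
$$
R(g)\geq(1-\chi)\,R(g^0)+\chi\,\Big(R(\gamma^0_s)-\frac{n}{n-1}\,k^2-C\,\delta\Big).
$$
By \eqref{k condition}, the right side is non-negative if $\delta$ is sufficiently small.
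\end{proof}

\section{Mean-convex hypersurfaces that cross the corner}\label{collar section}

From now on, $\Sigma=S^{n-1}$. We fix $\gamma\in\mathcal P$ and $\theta\in(0,1]$. Gradients, Laplacians, norms, and integrals on $\Sigma$ refer to $\gamma$. In this section, the constants $c,\,C>0$, the constants implicit in $O(\,\cdot\,)$, and the required smallness of $\varepsilon>0$ depend only on $\gamma$ and $\theta$.

\begin{lem}\label{function}
For every sufficiently small $\varepsilon>0$, there is $u\in C^\infty(\Sigma)$ such that
\begin{itemize}
\item $u\geq\varepsilon$ and $|u|_{C^4(\Sigma)}\leq\varepsilon^{3/4}$,
\item $\Delta u\leq\theta\,\varepsilon/3$,
\item $\int_\Sigma u\leq C\,\varepsilon$, and
\item $\int_\Sigma|\nabla u|^2\geq c\,\varepsilon^2\,|\log\varepsilon|$.
\end{itemize}
\end{lem}

\begin{proof}
Let $A=|\Sigma|_\gamma$, fix $x_0\in\Sigma$, and let $p_t>0$ be the heat kernel of $(\Sigma,\gamma)$ with pole $x_0$. As on every closed manifold, $A\,p_t-1$ decays exponentially in every $C^j$-norm as $t\to\infty$. Moreover, for $0<t\leq1$,
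$$
|p_t|_{C^4(\Sigma)}\leq C\,t^{-\frac{n+3}{2}}\qquad\text{and}\qquad p_t(x_0)\geq c\,t^{-\frac{n-1}{2}}\geq c\,t^{-1}.
$$
Given $\lambda\in(0,1/2)$, let
$$
\zeta=\int_\lambda^\infty(A\,p_t-1)\,\mathrm dt .
$$
Then $\int_\Sigma\zeta=0$ and $|\zeta|_{C^4(\Sigma)}\leq C\,\lambda^{-\frac{n+1}{2}}$. Since $p_t>0$, there is $C_1>0$, independent of $\lambda$, with $\zeta\geq-C_1$. The heat equation gives
$$
\Delta\zeta=1-A\,p_\lambda\leq1 .
$$
Integrating by parts and using the semigroup property, we find
$$
\int_\Sigma|\nabla\zeta|^2=A\int_\Sigma\zeta\,p_\lambda=A\int_{2\,\lambda}^\infty(A\,p_t(x_0)-1)\,\mathrm dt\geq c\,|\log\lambda|-C .
$$
We take $\lambda=\varepsilon^{\frac{1}{3\,(n+1)}}$ and $u=\varepsilon+\frac13\,\theta\,\varepsilon\,(\zeta+C_1)$. Then $|u|_{C^4(\Sigma)}=O(\varepsilon^{5/6})$, and $u$ has all the stated properties when $\varepsilon$ is small.
\end{proof}

Next, we consider a smooth metric
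$$
g^0=ds^2+e^{\frac{2\,f^0}{n-1}}\,\gamma\qquad\text{on }\Sigma\times[s_0,a],\quad a>0,
$$
with $R(g^0)\geq0$ such that $f^0=0$ and $\theta\,\varepsilon\leq\partial_sf^0\leq\varepsilon$ on $\Sigma\times\{0\}$. We assume that we are in one of two cases.
\begin{itemize}
\item[(a)] $s_0=0$.
\item[(b)] $s_0=-1/2$ and, for $s\leq0$, the function $f^0$ depends only on $s$ and satisfies $\theta\,\varepsilon\leq\partial_sf^0\leq2\,(n-1)$.
\end{itemize}
No further bounds on $g^0$ or $a$ are assumed.

Let $u$ be the function from Lemma \ref{function} and set
\begin{equation}\label{k def}
k=\frac{\theta\,\varepsilon}{3}+\Delta u .
\end{equation}
Then $k\leq2\,\theta\,\varepsilon/3$ and $|k|_{C^2(\Sigma)}=O(\varepsilon^{3/4})$. Hence \eqref{k condition} holds for small $\varepsilon$. We apply Proposition \ref{smoothing} for $s\geq0$ and keep $g^0$ for $s\leq0$. This yields a smooth metric
$$
g=ds^2+e^{\frac{2\,f}{n-1}}\,\gamma\qquad\text{on }\Sigma\times[s_0,\infty).
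$$
We choose $\delta\in(0,\varepsilon^3)$, depending on $g^0$ and $\varepsilon$, so small that
$$
|f(\,\cdot\,,s)|_{C^2(\Sigma)}\leq\varepsilon^3\qquad\text{and}\qquad k\leq\partial_sf\leq2\,\varepsilon\qquad\text{for }0\leq s\leq\delta .
$$
For $s\geq\delta$, we then have
\begin{equation}\label{f formula}
f(x,s)=s\,k(x)+w(x)\qquad\text{where}\qquad|w|_{C^2(\Sigma)}=O(\varepsilon^3).
\end{equation}
Let $U=\{(x,s)\in\Sigma\times[s_0,\infty):|s|\leq2\,\varepsilon^{3/4}\}$. Checking the ranges $s\leq0$, $0\leq s\leq\delta$, and $s\geq\delta$ one at a time, we see that
\begin{equation}\label{f bounds}
\partial_sf\geq k,\qquad \partial_sf=O(1),\qquad\text{and}\qquad|f|+|\nabla f|=O(\varepsilon^{3/4})\qquad\text{in }U .
\end{equation}
Here, $\nabla f$ is the gradient in the variable $x$.

\begin{lem}\label{collar curvature}
If $\varepsilon>0$ is sufficiently small, then $R(g)\geq0$ in $U$.
\end{lem}

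\begin{proof}
For $s\leq\delta$, this holds by assumption and by Proposition \ref{smoothing}. For $\delta\leq s\leq2\,\varepsilon^{3/4}$, \eqref{f formula} gives $\partial_sf=k$, $\partial_s^2f=0$, and $|f(\,\cdot\,,s)|_{C^2(\Sigma)}=O(\varepsilon^{3/2})$. By Lemma \ref{scalar formula}, $R(g)=R(\gamma)+O(\varepsilon^{3/2})>0$ there.
\end{proof}

The mean curvature of a hypersurface involves only first derivatives of the metric. For this reason, the next estimate does not depend on $\delta$; cp.~\cite[\S3]{EK}.

\begin{lem}\label{barriers}
Let $\varepsilon>0$ be sufficiently small and let $F(x,s)=s-u(x)$. At every point of $U$, the level set of $F$ through this point has mean curvature at least $\theta\,\varepsilon/4$ with respect to the normal in the direction of increasing $F$.
\end{lem}

\begin{proof}
Near the point in question, the level set is the graph of $v=u+t$ for a constant $t$. Let $r$ and $W$ be as in Lemma \ref{graph formula}. By \eqref{f bounds} and Lemma \ref{function}, we have at this point
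$$
r=1+O(\varepsilon^{3/4})\qquad\text{and}\qquad\nabla r=\frac{r}{n-1}\,(\nabla f+\partial_sf\,\nabla u)=O(\varepsilon^{3/4}).
$$
Hence $W=1+O(\varepsilon^{3/2})$ and $\nabla W=O(\varepsilon^{3/2})$. By Lemma \ref{graph formula}, the mean curvature equals
$$
\partial_sf-\Delta u+O(\varepsilon^{3/2}).
$$
By \eqref{f bounds} and \eqref{k def}, $\partial_sf-\Delta u\geq k-\Delta u=\theta\,\varepsilon/3$.
\end{proof}

\begin{lem}\label{area}
Let $\varepsilon>0$ be sufficiently small and let $T=\{(x,u(x)):x\in\Sigma\}$. The metric induced on $T$ belongs to $\mathcal P$, and
$$
|T|_g\leq|\Sigma|_\gamma-c\,\varepsilon^2\,|\log\varepsilon| .
$$
\end{lem}

\begin{proof}
Since $\delta<u\leq\varepsilon^{3/4}$, the hypersurface $T$ lies in the interior of $U$ and \eqref{f formula} holds along it. The induced metric is therefore
$$
e^{\frac{2\,(u\,k+w)}{n-1}}\,\gamma+du\otimes du .
$$
It differs from $\gamma$ by $O(\varepsilon^{3/2})$ in $C^2(\Sigma)$, so it belongs to $\mathcal P$. Its area element is
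$$
1+u\,k+\frac12\,|\nabla u|^2+O(\varepsilon^3)
$$
times that of $\gamma$. By \eqref{k def},
$$
\int_\Sigma u\,k=\frac{\theta\,\varepsilon}{3}\int_\Sigma u-\int_\Sigma|\nabla u|^2 .
$$
Using $\int_\Sigma u=O(\varepsilon)$, we obtain
$$
|T|_g=|\Sigma|_\gamma-\frac12\int_\Sigma|\nabla u|^2+O(\varepsilon^2).
$$
The energy bound in Lemma \ref{function} completes the proof.
\end{proof}

\section{Extension to an asymptotically flat end}

The construction in this section is that of C.~Mantoulidis and R.~Schoen \cite{MS}, which A.~J.~Cabrera Pacheco and P.~Miao \cite{CM} have carried over to higher dimensions. We include the argument because we need the extension to continue a given collar smoothly.

\begin{prop}\label{extension}
Let $g^0=ds^2+\gamma^0_s$ be a smooth metric on $\Sigma\times[0,a]$ with $R(g^0)\geq0$, $H^0_0>0$, and $\gamma^0_0\in\mathcal P$. Let $\kappa>0$. There is a smooth metric $g=ds^2+\gamma_s$ on $\Sigma\times[0,\infty)$ such that
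\begin{itemize}
\item $g=g^0$ near $\Sigma\times\{0\}$,
\item $R(g)\geq0$ and every slice $\Sigma\times\{s\}$ has positive mean curvature, and
\item outside of a compact set, $g$ is isometric to a Schwarzschild end of mass
$$
m(g)\leq\frac12\,\bigg(\frac{|\Sigma|_{\gamma^0_0}}{\omega_{n-1}}\bigg)^{\frac{n-2}{n-1}}+\kappa .
$$
\end{itemize}
\end{prop}

\begin{proof}
Join $\gamma^0_0$ to a round metric by a smooth path of metrics with positive scalar curvature. After scaling, all metrics on this path have the same area. Let $\beta>0$ be such that their scalar curvatures exceed $4\,\beta$. Choose a constant $b>0$ with $b<H^0_0$ and $\frac{n}{n-1}\,b^2<\beta$. On $\Sigma\times[0,\delta]$, let $g$ be the metric from Proposition \ref{smoothing} with $k=b$.

If $\delta$ is small, $\gamma_\delta$ is close to $\gamma^0_0$ in $C^2(\Sigma)$. We precede our path by the segment from $\gamma_\delta$ to $\gamma^0_0$, scale by factors close to $1$, and reparametrize. This gives a smooth path $\sigma_t$ from $\gamma_\delta$ to a round metric with constant area and $R(\sigma_t)>3\,\beta$. Since the area is constant, we can solve
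$$
\Delta_{\sigma_t}\psi_t=-\frac12\,\operatorname{tr}_{\sigma_t}\partial_t\sigma_t
$$
with $\psi_t$ depending smoothly on $t$. After pulling back by the flow of the time-dependent vector field $\nabla^{\sigma_t}\psi_t$, we may assume that the area element of $\sigma_t$ is independent of $t$. Traversing this path slowly, we obtain $L>\delta$ and a smooth family $\{\sigma_s\}_{s\geq\delta}$ with fixed area element such that
\begin{itemize}
\item $\sigma_s=\gamma_\delta$ for $s$ near $\delta$,
\item $\sigma_s$ is a fixed round metric for $s\geq L$, and
\item $R(\sigma_s)>3\,\beta$ and $\frac14\,|\partial_s\sigma_s|^2_{\sigma_s}<\beta$.
\end{itemize}
Let $\eta>0$ be such that $e^{-\frac{2\,\eta}{n-1}}\geq2/3$. Choose a smooth concave function $\varphi:[\delta,\infty)\to[0,\eta]$ with $\varphi'>0$ and with $\varphi(s)=b\,(s-\delta)$ for $s$ near $\delta$. We continue $g$ smoothly by setting $\gamma_s=e^{\frac{2\,\varphi(s)}{n-1}}\,\sigma_s$ for $s\geq\delta$. These slices have mean curvature $\varphi'\in(0,b]$. By Lemma \ref{scalar formula},
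$$
R(g)>2\,\beta-\beta-\beta=0 .
$$

For $s\geq L$, the metric is rotationally symmetric and the radius $r(s)$ of the slices satisfies $r'>0$. It therefore has the form \eqref{rot metric} with $\mu'>0$ and $2\,\mu(r)<r^{n-2}$. Let $r_1=r(L+1)$ and $r_2=r(L+2)$. We multiply $\mu'$ by a cut-off function with values in $[0,1]$ that equals $1$ for $r\leq r_1$ and $0$ for $r\geq r_2$, and integrate. We obtain a smooth non-decreasing function $\tilde\mu$ on $[r(L),\infty)$ that agrees with $\mu$ for $r\leq r_1$ and equals a constant $m\leq\mu(r_2)$ for $r\geq r_2$. It satisfies $2\,\tilde\mu(r)<r^{n-2}$ everywhere. Replacing $\mu$ by $\tilde\mu$ preserves $R(g)\geq0$ and the positivity of the mean curvature; see \eqref{rot formulas}. The new metric has a Schwarzschild end of mass
$$
m<\frac{r_2^{n-2}}{2}\leq\frac12\,\bigg(\frac{e^\eta\,|\Sigma|_{\gamma_\delta}}{\omega_{n-1}}\bigg)^{\frac{n-2}{n-1}} .
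$$
It remains to take $\delta$ and $\eta$ sufficiently small.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s$ be the signed distance from $\partial\Omega$, negative inside of $\Omega$. Away from the center, the given metric has the form $g^0=ds^2+r(s)^2\,\bar\gamma$ with $r(0)=1$. In $\Omega$, we have $0<r'\leq1$; see Appendix \ref{rot appendix}. Hence the center has distance at least $1$ from $\partial\Omega$, and $r\geq1/2$ on $[-1/2,0]$. The function $f^0=(n-1)\,\log r$ thus satisfies $\theta\,\varepsilon\leq\partial_sf^0\leq2\,(n-1)$ on $[-1/2,0]$. We are in case (b) of Section \ref{collar section} with $\gamma=\bar\gamma$. In particular, the constants in that section depend only on $n$ and $\theta$.

Let $g$, $u$, $U$, $F$, and $T$ be as in Section \ref{collar section}. Then
$$
D=\Omega\cup\{(x,s):0\leq s\leq u(x)\}
$$
is a smooth Riemannian ball with boundary $T$ that contains $\Omega$ isometrically. By Lemma \ref{collar curvature}, its scalar curvature is non-negative. By Lemma \ref{collar curvature}, Lemma \ref{barriers}, and Lemma \ref{area}, a thin normal collar on the outer side of $T$ satisfies the hypotheses of Proposition \ref{extension}. We apply this proposition with $\kappa=\varepsilon^2$ and attach the resulting end $E$ to $D$ along $T$. The manifold $M=D\cup E$ is diffeomorphic to $\mathbb R^n$. Its metric, again denoted by $g$, is smooth and complete, has non-negative scalar curvature, and is Schwarzschild outside of a compact set. By Lemma \ref{area},
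$$
m(g)\leq\frac12\,\bigg(\frac{|T|_g}{\omega_{n-1}}\bigg)^{\frac{n-2}{n-1}}+\varepsilon^2\leq\frac12-c\,\varepsilon^2\,|\log\varepsilon|
$$
with a smaller constant $c>0$. This is less than $m_S(\Omega)$ if $\varepsilon_0$ is sufficiently small.

To see that $(M,g)$ is horizon-free, suppose that $N$ is a closed immersed minimal hypersurface in $M$. We use Lemma \ref{maximum principle} three times.

First, assume that $N$ meets $E\setminus T$. Then the distance from $T$ attains a positive maximum on $N\cap E$. This is impossible, because the slices of $E$ have positive mean curvature. Hence $N\subset D$.

Second, assume that $N$ contains a point with $s\geq0$. Then the maximum of $F$ on the compact set $N\cap U$ is at least $-\varepsilon^{3/4}$. At a point where it is attained, we have $s=F+u>-\varepsilon^{3/4}$ and $s\leq u\leq\varepsilon^{3/4}$. This point is therefore a local maximum of $F$ on $N$, contrary to Lemma \ref{barriers}. Hence $N\subset\Omega$.

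Third, the distance from the center of $\Omega$ now attains a positive maximum on $N$. This is impossible, because the centered spheres in $\Omega$ have positive mean curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{data}]
Let $f^0(x,s)=s\,H(x)$ and $g^0=ds^2+e^{\frac{2\,f^0}{n-1}}\,\gamma$. By Lemma \ref{scalar formula},
$$
R(g^0)=R(\gamma)-\frac{n}{n-1}\,H^2>0\qquad\text{on }\Sigma\times\{0\}
$$
if $\varepsilon$ is small. Hence $R(g^0)\geq0$ on $\Sigma\times[0,a]$ for some $a>0$, and we are in case (a) of Section \ref{collar section}. Let $D=\{(x,s):0\leq s\leq u(x)\}$ and attach an end $E$ along $T$ as in the previous proof. The metric agrees with $g^0$ near the boundary, so it induces the data $\gamma$ and $H$. The mass bound follows from Proposition \ref{extension} with $\kappa=\varepsilon^2$ and from Lemma \ref{area}.

As before, a closed immersed minimal hypersurface would lie in $D$. Since $D\subset U$, a maximum point of $F$ on it would contradict Lemma \ref{barriers} and Lemma \ref{maximum principle}.
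\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Scale lengths in $B_\rho$ by $1/\sin\rho$. The boundary becomes a unit sphere with mean curvature $\varepsilon=(n-1)\,\cos\rho$, and the smaller centered spheres have larger mean curvature. Theorem \ref{main} applies with $\theta=1$. Both $m_B$ and $m_S$ scale like length to the power $n-2$, which proves the first statement.

For the second statement, let $\varepsilon>0$ be small and define $m>0$ and $r_0\in(0,1)$ by
$$
1-2\,m=\frac{\varepsilon^2}{(n-1)^2}\qquad\text{and}\qquad1-2\,m\,r_0^{2-n}=\frac{\varepsilon^2}{4\,(n-1)^2}.
$$
Let $\mu$ be smooth and non-decreasing with $\mu=0$ on $[0,r_0]$ and $\mu=m$ on $[(1+r_0)/2,\infty)$. Then \eqref{rot metric} is a smooth metric on $\mathbb R^n$ with non-negative scalar curvature and mass $m$. It is horizon-free by Lemma \ref{maximum principle}. By \eqref{rot formulas}, the sphere $\{r=1\}$ has mean curvature $\varepsilon$ and all smaller centered spheres have mean curvature at least $\varepsilon/2$. Theorem \ref{main} with $\theta=1/2$ shows that $\Omega=\{r\leq1\}$ satisfies $m_B(\Omega)<m_S(\Omega)=m$.
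\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
We have $m_H(\partial\Omega)=m_S(\Omega)$, so the two inequalities follow from Theorem \ref{main} and Theorem \ref{HI thm}. The region $\{r\geq1\}$ of the Schwarzschild manifold of mass $m_S(\Omega)$ is a static vacuum extension of the boundary data of $\Omega$. Since $m_S(\Omega)>m_B(\Omega)$, a static vacuum extension of mass $m_B(\Omega)$ would be a second one.
\end{proof}

\appendix

\section{Rotationally symmetric metrics}\label{rot appendix}

A metric $ds^2+r(s)^2\,\bar\gamma$ with $r'>0$ can be written as
\begin{equation}\label{rot metric}
g=\big(1-2\,\mu(r)\,r^{2-n}\big)^{-1}\,dr^2+r^2\,\bar\gamma
\end{equation}
with $2\,\mu=r^{n-2}\,(1-(r')^2)<r^{n-2}$. Its scalar curvature and the mean curvature of its centered spheres are
\begin{equation}\label{rot formulas}
R(g)=2\,(n-1)\,r^{1-n}\,\mu'(r)\qquad\text{and}\qquad H=\frac{n-1}{r}\,\sqrt{1-2\,\mu(r)\,r^{2-n}} .
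\end{equation}
Thus $\mu(r)$ is the spherical mass \eqref{spherical} of the sphere of radius $r$. If $\mu$ equals a constant $m$ for large $r$, then $g$ has a Schwarzschild end, which is asymptotically flat with ADM mass $m$. If $g$ closes up smoothly at $r=0$ and $R(g)\geq0$, then $\mu\geq\mu(0)=0$ and hence $r'\leq1$.

\section{Curvature formulas and the maximum principle}

We collect three standard facts that are used above. Here, $\Sigma$ has dimension $n-1$.

\begin{lem}\label{scalar formula}
Let $g=ds^2+\gamma_s$ with $\gamma_s=e^{\frac{2\,f}{n-1}}\,\sigma_s$, where the metrics $\sigma_s$ on $\Sigma$ all have the same area element. The slice $\Sigma\times\{s\}$ has mean curvature $H=\partial_sf$, and
$$
R(g)=R(\gamma_s)-2\,\partial_sH-\frac{n}{n-1}\,H^2-\frac14\,|\partial_s\sigma_s|^2_{\sigma_s}.
$$
\end{lem}

\begin{proof}
The second fundamental form is $h=\frac12\,\partial_s\gamma_s$. Since $\partial_s\sigma_s$ is trace-free, $H=\partial_sf$ and $|h|^2=\frac{1}{n-1}\,H^2+\frac14\,|\partial_s\sigma_s|^2_{\sigma_s}$. Now combine the identity $\partial_sH=-|h|^2-\operatorname{Ric}(\partial_s,\partial_s)$ with the Gauss equation $R(g)=R(\gamma_s)+2\operatorname{Ric}(\partial_s,\partial_s)+|h|^2-H^2$.
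\end{proof}

\begin{lem}\label{graph formula}
Let $g=ds^2+e^{\frac{2\,f}{n-1}}\,\gamma$ and let $v$ be a smooth function on $\Sigma$. Set
$$
r(x)=e^{\frac{f(x,v(x))}{n-1}}\qquad\text{and}\qquad W=\sqrt{1+r^{-2}\,|\nabla v|^2},
$$
where all operations on $\Sigma$ refer to $\gamma$. The mean curvature of the graph $\{s=v\}$ with respect to the upward normal is
$$
\bigg(W-\frac{W^2-1}{(n-1)\,W}\bigg)\,\partial_sf-r^{1-n}\,\operatorname{div}\bigg(\frac{r^{n-3}\,\nabla v}{W}\bigg).
$$
\end{lem}

\begin{proof}
The area of the graph is $\int_\Sigma r^{n-1}\,W$. A variation $\dot v$ has normal speed $\dot v/W$, so the first variation of area is $\int_\Sigma H\,r^{n-1}\,\dot v$. We obtain the formula by differentiating the area integral directly and integrating by parts.
\end{proof}

\begin{lem}\label{maximum principle}
Let $F$ be a smooth function near a point $p$ of a Riemannian manifold with $dF(p)\neq0$. Assume that the level set of $F$ through $p$ has mean curvature $H>0$ at $p$ with respect to the normal in the direction of increasing $F$. If $N$ is an immersed minimal hypersurface without boundary through $p$, then $F|_N$ does not have a local maximum at $p$.
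\end{lem}

\begin{proof}
At a local maximum, $T_pN=\ker dF(p)$. Since $N$ is minimal, $\Delta_NF(p)$ is the trace of the Hessian of $F$ over $\ker dF(p)$. This trace equals $|dF(p)|\,H>0$, which cannot happen at a local maximum.
\end{proof}

\end{document}
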